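\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\Spec}{Spec}

\title{Unramified cohomology of very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a very general hypersurface of degree at least $4$ and dimension $n\geq 3$, in characteristic different from $2$, acquires a non-constant unramified cohomology class over a field extension of transcendence degree at most $3n+5$. This strengthens the theorems of Hotchkiss and of B\"ohning, Graf von Bothmer, Pirutka and Zhang that such hypersurfaces have no decomposition of the diagonal. The class is an explicit symbol. The main tool is a vanishing result for symbols in function fields over henselian valued fields.
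\end{abstract}

\maketitle

\section{Introduction}

Artin and Mumford \cite{AM72} found a unirational variety that is not stably rational by exhibiting a nonzero Brauer class on it. Colliot-Th\'el\`ene and Ojanguren \cite{CTO89} extended this obstruction to unramified cohomology of any degree. The obstruction becomes stronger if one also allows extensions of the ground field.

Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic different from $2$. Its unramified cohomology with $\Z/2$-coefficients is \emph{universally trivial} if
$$
H^i(L,\Z/2)\longrightarrow H^i_{\nr}(X_L,\Z/2)
$$
is an isomorphism for every $i$ and every field extension $L/k$, see \cite{ACTP17}. There are implications
$$
\text{stably rational}\ \Longrightarrow\ \text{decomposition of the diagonal}\ \Longrightarrow\ H^\ast_{\nr}\text{ universally trivial}.
$$
Merkurjev \cite[Theorem 2.11]{Mer08} showed that the second implication can be reversed if Galois cohomology is replaced by the collection of all cycle modules. His argument uses a cycle module made from the zero-cycles of $X$, and it does not produce a Galois cohomology class.

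For very general hypersurfaces of degree at least $4$, the middle property is now known to fail. The proofs rest on the specialization method of Voisin \cite{Voi15}, as developed by Colliot-Th\'el\`ene and Pirutka \cite{CTP16} and by Schreieder \cite{Sch19}. Quartics of dimension $3$, $4$, $5$ and $6$ were treated in \cite{CTP16}, \cite{Tot16}, \cite{PS23} and \cite{Ott26}. Hotchkiss \cite{Hot26} then settled all degrees $d\geq5$, and B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ26} settled quartics of every dimension. Liang and Xu \cite{LX26} added characteristic $2$.

In these proofs the obstruction lives on a degeneration, and no class on the smooth hypersurface is obtained. In low degrees there is often no such class. For instance, the third unramified cohomology of a smooth complex Fano hypersurface of dimension at least $5$ is universally trivial \cite{CT15}. In contrast, Voisin \cite{Voi15} found unirational threefolds whose third unramified cohomology is not universally trivial, using their intermediate Jacobians.

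In this paper we construct an unramified class on the smooth hypersurface itself.

\begin{theorem}\label{thm:main}
Let $k$ be an uncountable algebraically closed field of characteristic different from $2$. Let $X\subset\PP^{n+1}_k$ be a very general hypersurface of degree $d\geq4$ and dimension $n\geq3$. Then the unramified cohomology of $X$ is not universally trivial. More precisely, there are a field extension $L/k$ of transcendence degree at most $3n+5$ and an integer $i$ such that
$$
H^i(L,\Z/2)\longrightarrow H^i_{\nr}(X_L,\Z/2)
$$
is not surjective.
\end{theorem}

The proof treats all $d\geq 4$ and $n\geq 3$ at once, and it does not use the failure of the decomposition of the diagonal as an input. It also gives examples defined over $\Q$ and over $\F_p(\tau)$ for odd $p$.

Two ingredients come from earlier work. The use of a quadric that is close to a subform of a Pfister form is due to Schreieder \cite{Sch19}, following Hassett, Pirutka and Tschinkel \cite{HPT18}. Realizing such a quadric inside a quartic, by weighted products of $2\times2$ minors vanishing on a Segre variety, is the idea of \cite[Section 4]{BBPZ26}. We use a variant of their equations and prove all that we need about it. The passage from local information to a global class has a precedent in real geometry, where connected components are separated by global classes after multiplication by a high power of $2$ or of the symbol $(-1)$, see \cite{Mah82,CTPa90}.

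Section \ref{sec:prelim} collects the facts on unramified cohomology and valued fields that we use. Section \ref{sec:main} contains the proof, in four parts. We first prove a vanishing result for symbols, and then deduce from it a criterion for the existence of a non-constant unramified class. In the third part we write down the hypersurfaces. In the last part we check the criterion for them and deduce Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and notations}
All fields, including the residue fields of all valuations, have characteristic different from $2$. A \emph{variety} is an integral separated scheme of finite type over a field. A hypersurface is \emph{very general} if it has an equation whose coefficients are algebraically independent over the prime field.

For a field $E$ we write $H^i(E):=H^i(E,\Z/2)$. The class of $a\in E^\ast$ in $H^1(E)=E^\ast/E^{\ast2}$ is denoted by $(a)$, and $(a_1,\dots,a_i):=(a_1)\cup\dots\cup(a_i)$. We put $[m]:=\{1,\dots,m\}$ and $x^I:=\prod_{i\in I}x_i$ for $I\subset[m]$.

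\subsection{Unramified cohomology}
Let $X$ be a smooth, proper and geometrically integral variety over a field $L$. Every prime divisor $D\subset X$ defines a residue map $\partial_D\colon H^i(L(X))\to H^{i-1}(L(D))$. The group $H^i_{\nr}(X,\Z/2)$ is the intersection of the kernels of these maps, see \cite{CT95}. The map $\partial_D$ factors through the cohomology of the completion of $L(X)$ along $D$. If $u_2,\dots,u_i$ are units along $D$, then
\begin{equation}\label{eq:residue}
\partial_D(u_1,u_2,\dots,u_i)=\operatorname{ord}_D(u_1)\cdot(u_2|_D,\dots,u_i|_D).
\end{equation}
An unramified class can be evaluated at any point of $X$. It is called \emph{constant} if it comes from $H^i(L)$.

\begin{lemma}\label{lem:basechange}
Let $K\subset k$ be algebraically closed fields and let $X$ be a smooth proper $K$-variety. Let $L/K$ be a field extension and let $L'$ be the fraction field of $L\otimes_Kk$. Then a non-constant class $\gamma\in H^i_{\nr}(X_L,\Z/2)$ remains non-constant on $X_{L'}$.
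\end{lemma}

\begin{proof}
Choose $o\in X(K)$. After subtracting a constant we may assume that $\gamma(o)=0$. It then suffices to show that $H^i(L(X))\to H^i(L'(X))$ is injective. The field $k$ is a directed union of function fields of $K$-varieties $V$, and $L'(X)$ is the union of the function fields of the varieties $V_{L(X)}$. Each of these has a smooth rational point, so the cohomology of $L(X)$ injects into that of its function field.
\end{proof}

\subsection{Valued fields}\label{sec:valued}
We refer to \cite{EP05} for valuation theory. Valuations are written additively and may have any rank. An element $u$ is a \emph{$1$-unit} for a valuation $w$ if $w(u-1)>0$. In a henselian field every $1$-unit is a square.

Let $(E,w)$ be a valued field with residue field $\kappa$. The \emph{Gauss extension} of $w$ to $E(t_1,\dots,t_N)$ assigns to a polynomial the minimum of the values of its coefficients. It has the same value group as $w$, and its residue field is $\kappa(t_1,\dots,t_N)$.

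If $E$ is henselian and its value group is divisible, then its inertia group has no tame part. It is therefore trivial or a pro-$p$ group for an odd prime $p$. Hence there is an isomorphism
\begin{equation}\label{eq:inflation}
H^\ast(\kappa)\overset{\cong}{\longrightarrow}H^\ast(E).
\end{equation}
It is compatible with extensions of such fields, and it sends $(\bar u_1,\dots,\bar u_i)$ to $(u_1,\dots,u_i)$ for units $u_j$ with residues $\bar u_j$.

\subsection{Pfister forms}
Let $F$ be a field in which $-1$ is a square, and let $x_1,\dots,x_m\in F^\ast$. The diagonal quadratic form with coefficients $x^I$, $I\subset[m]$, is the Pfister form of the symbol $\alpha=(x_1,\dots,x_m)$. If it is isotropic, then $\alpha=0$, see \cite{EL72}. We use this as follows.

\begin{lemma}\label{lem:pfister}
Let $B$ be a collection of at least two subsets of $[m]$. For $I\in B$ let $T_I\in x^I\cdot F^{\ast2}$, and put $S=\sum_{I\in B}T_I$. Then for each $I\in B$ the class $\alpha$ vanishes over $F\big(\sqrt{1-S/T_I}\,\big)$.
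\end{lemma}

\begin{proof}
The identity $(1-S/T_I)\,T_I+\sum_{J\neq I}T_J=0$ shows that the Pfister form is isotropic over this field.
\end{proof}

\section{Very general hypersurfaces have non-constant unramified classes}\label{sec:main}

We first sketch the argument. We work over an algebraically closed valued field $K$ and choose a smooth hypersurface $X$ which, on a certain bounded region, is very close to a quadric bundle over a torus with coordinates $x_1,\dots,x_m$. The symbol $\alpha=(x_1,\dots,x_m)$ is nonzero in the interior of this region and vanishes locally along its boundary. Outside the region we have no control over $\alpha$.

We cut $\alpha$ off at the boundary by multiplying it with a symbol that involves new variables $t_j$. The product is still ramified, but its residues vanish locally at every valuation. Locally trivial classes need not be trivial. To make the residues vanish, we multiply by a symbol in further variables $s_l$ and pass to the henselization $L$ of $K(t,s)$. In the interior of the region these operations only multiply $\alpha$ by a symbol in independent variables, so the resulting unramified class is not constant.

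\subsection{A vanishing result for symbols}

\begin{proposition}\label{prop:vanishing}
Let $(L,v)$ be a henselian valued field, let $E/L$ be a field extension, and let $u_1,\dots,u_r\in E^\ast$. Assume that for every valuation $w$ of $E$ extending $v$, at least one $u_i$ is a $1$-unit for $w$. Then $(u_1,\dots,u_r)=0$ in $H^r(E)$.
\end{proposition}

\begin{proof}
Let $\OO$ be the valuation ring of $L$. Let $Z\subset(\PP^1_\OO)^r$ be the reduced closure of the image of the $E$-point $(u_1,\dots,u_r)$. It is proper over $\OO$. We denote its special fibre by $Z_0$ and its projections by $p_i\colon Z\to\PP^1_\OO$. Let $Z_i\subset Z_0$ be the fibre of $p_i$ over the point $1$ of the special fibre of $\PP^1_\OO$.

We claim that the closed sets $Z_1,\dots,Z_r$ cover $Z_0$. For $z\in Z_0$, the local ring $\OO_{Z,z}\subset E$ is dominated by a valuation ring of $E$. This ring dominates $\OO$, so its valuation $w$ extends $v$. Some $u_i$ is a $1$-unit for $w$, and then $z\in Z_i$.

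Let $j\colon\mathbb{G}_{m,\OO}\hookrightarrow\PP^1_\OO$ be the inclusion and consider the complex of \'etale sheaves $\KK=\tau_{\leq1}Rj_\ast\Z/2$. The Kummer class of the coordinate is an element
$$
\xi\in H^1(\mathbb{G}_{m,\OO},\Z/2)=H^1(\PP^1_\OO,\KK).
$$
Put $\KK_i=p_i^\ast\KK$ and $\xi_i=p_i^\ast\xi$. The pullback of $\KK_i$ to $\Spec E$ is $\Z/2$, and the pullback of
$$
\xi_1\cup\dots\cup\xi_r\in H^r(Z,\KK_1\otimes_{\Z/2}\dots\otimes_{\Z/2}\KK_r)
$$
is $(u_1,\dots,u_r)$. For a proper scheme over a henselian local ring, restriction to the special fibre is an isomorphism on the cohomology of torsion sheaves \cite[XII, Corollaire 5.5]{SGA4}, and hence of bounded complexes of torsion sheaves. It is therefore enough to show that this product vanishes on $Z_0$.

The restriction of $\xi_i$ to $Z_i$ is the Kummer class of $1$, which is zero. So $\xi_i|_{Z_0}$ lifts to $H^1(Z_0,j_{i!}j_i^\ast\KK_i)$, where $j_i$ is the inclusion of $Z_0\setminus Z_i$ in $Z_0$. The product therefore lifts to the cohomology of $\bigotimes_i j_{i!}j_i^\ast\KK_i$. All stalks of this complex are zero, because the $Z_i$ cover $Z_0$.
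\end{proof}

\subsection{A criterion for the existence of unramified classes}

\begin{proposition}\label{prop:criterion}
Let $(K,v)$ be an algebraically closed valued field and let $X$ be a smooth proper $K$-variety with function field $F$. Let $\alpha=(x_1,\dots,x_m)\in H^m(F)$ with $m\geq1$. Let $f_1,\dots,f_p\in F^\ast$ and $c_1,\dots,c_q\in F$. Assume the following.
\begin{enumerate}
\item For each $i$, a $K^\ast$-multiple of $x_i$ and a $K^\ast$-multiple of $x_i^{-1}$ occur among the $f_j$.
\item For each $l$, the class $\alpha$ vanishes over $F(\sqrt{c_l})$.
\item If $w$ is a valuation of $F$ extending $v$ with $\min_jw(f_j)=0$, then some $c_l$ is a $1$-unit for $w$.
\item There is a valuation $w_0$ of $F$ extending $v$, with the same value group, such that $w_0(f_j)>0$ for all $j$, the $x_i$ are units, and $(\bar x_1,\dots,\bar x_m)\neq0$ in the cohomology of the residue field of $w_0$.
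\end{enumerate}
Let $L$ be the henselization of $K(t_1,\dots,t_p,s_1,\dots,s_q)$ for the Gauss extension of $v$. Then
$$
\gamma=\alpha\cup(t_1+f_1^2,\dots,t_p+f_p^2)\cup(s_1^2-1,\dots,s_q^2-1)
$$
is a non-constant element of $H^{m+p+q}_{\nr}(X_L,\Z/2)$.
\end{proposition}

\begin{proof}
Put $u_j=t_j+f_j^2$ and $n=\dim X$. In the first two steps we fix a prime divisor $D\subset X_L$ and show that $\partial_D\gamma=0$.

\textit{Step 1.} We reduce to the case where $D$ is a zero of exactly one $u_j$. If some $f_j$ has a pole along $D$, then $u_j=f_j^2(1+t_j/f_j^2)$ is a square in the completion along $D$, and $\partial_D\gamma=0$. We may therefore assume that all $f_j$ are regular along $D$. By (1), the $x_i$ are then units along $D$. If all $u_j$ are units as well, there is nothing to prove. So assume, after renumbering, that $u_1$ vanishes on $D$.

Let $z\in X$ be the image of the generic point of $D$. The field $L(D)$ has transcendence degree $n+p+q-1$ over $K$. It is algebraic over the subfield generated by the residue field $\kappa(z)$ and the variables $t_j,s_l$. Since $t_1=-f_1(z)^2$ lies in $\kappa(z)$, comparing transcendence degrees shows that $z$ is the generic point of $X$ and that $t_2,\dots,t_p,s_1,\dots,s_q$ are algebraically independent over $F=\kappa(z)$. In particular, $u_2,\dots,u_p$ are units along $D$. By \eqref{eq:residue}, $\partial_D\gamma$ is a multiple of
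$$
\rho=\alpha\cup(u_2,\dots,u_p)\cup(s_1^2-1,\dots,s_q^2-1)\in H^\ast(L(D)).
$$

\textit{Step 2.} We show that $\rho=0$. We may assume that $\alpha\neq0$ in $H^m(F)$, so that no $c_l$ is a square by (2). Then $s_l^2-c_l$ is the norm of $s_l+\sqrt{c_l}$. By (2) and the projection formula, $\alpha\cup(s_l^2-c_l)=0$. Hence
$$
\rho=\alpha\cup\Big(1+\frac{t_2}{f_2^2},\dots,1+\frac{t_p}{f_p^2},\ \frac{s_1^2-c_1}{s_1^2-1},\dots,\frac{s_q^2-c_q}{s_q^2-1}\Big).
$$
We apply Proposition \ref{prop:vanishing} to the second symbol. Let $w$ be a valuation of $L(D)$ extending that of $L$. The elements $t_j$ and $s_l^2-1$ are units for $w$. Since $f_1^2=-t_1$, we have $w(f_1)=0$. If $w(f_j)<0$ for some $j\geq2$, then $1+t_j/f_j^2$ is a $1$-unit. Otherwise $\min_jw(f_j)=0$, and (3) applies to $w|_F$. Then some $c_l$ is a $1$-unit, and so is
$$
\frac{s_l^2-c_l}{s_l^2-1}=1+\frac{1-c_l}{s_l^2-1}.
$$
Thus $\rho=0$, and $\gamma$ is unramified.

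\textit{Step 3.} We show that $\gamma$ is not constant. Let $\kappa$ and $\kappa_0$ be the residue fields of $v$ and $w_0$. Let $\Omega$ be the henselization of $F(t,s)$ for the Gauss extension of $w_0$. It contains $L$ as a valued subfield, and hence it contains $L(X)=F(t,s)\otimes_{K(t,s)}L$. Both $L$ and $\Omega$ have the value group of $K$, which is divisible. So \eqref{eq:inflation} identifies $H^\ast(L)\to H^\ast(\Omega)$ with
$$
H^\ast(\kappa(t,s))\longrightarrow H^\ast(\kappa_0(t,s)).
$$
Since $w_0(f_j)>0$, the image of $\gamma$ in the right-hand group is
$$
(\bar x_1,\dots,\bar x_m,t_1,\dots,t_p,s_1^2-1,\dots,s_q^2-1).
$$
Taking successive residues along $t_j=0$ and $s_l=1$ sends this class to $(\bar x_1,\dots,\bar x_m)\neq0$. The same residues send a class from $\kappa(t,s)$ to the image of $H^m(\kappa)$. This group is zero, because $\kappa$ is algebraically closed and $m\geq1$.
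\end{proof}

\subsection{The hypersurfaces}
Fix $n\geq3$ and $d\geq4$. Let $(K,v)$ be an algebraically closed valued field with valuation ring $\OO$, and let $\tau\in K^\ast$ satisfy $v(\tau)>0$. We identify $\Z$ with a subgroup of the value group by setting $v(\tau)=1$.

There is a unique $m\geq2$ with
$$
2^{m-1}+m-2\leq n\leq 2^m+m-2.
$$
The subsets of $[m-1]$, together with $\{m\}$ and the sets $\{i,m\}$ for $i<m$, form a collection of $2^{m-1}+m$ sets which is closed under taking subsets. Adding one minimal missing set at a time, we enlarge it to a collection $\Delta$ of subsets of $[m]$ with the same property and with
$$
|\Delta|=\min(n+2,\,2^m).
$$
Put $r=n+2-|\Delta|$, so that $0\leq r\leq m$. We name the coordinates of $\mathbb{A}^{n+1}$
$$
W_I\quad(\emptyset\neq I\in\Delta),\qquad z_1,\dots,z_r,
$$
and we set $W_\emptyset=1$ and $x_i=W_{\{i\}}$.

Let $\Delta'=\{I\in\Delta:|I|\geq2\}$. For $I\in\Delta'$, let $i<j$ be the two smallest elements of $I$, and put $J=I\setminus\{i,j\}$ and $U=[j-1]\setminus\{i\}$. We define $a(I)=U\cup J$ and
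$$
P_I=\big(W_JW_I-W_{J\cup\{i\}}W_{J\cup\{j\}}\big)\big(W_UW_I-W_{U\cup\{i\}}W_{J\cup\{j\}}\big).
$$
All indices lie in $\Delta$, since they are subsets of $I$ or of $[m-1]$. We order the subsets of $[m]$ by the value of $\sum_{h\in I}2^h$.

\begin{lemma}\label{lem:minors}
Put $\eta_I=W_I-x^I$ for $I\in\Delta'$.
\begin{enumerate}
\item The polynomial $P_I-x^{a(I)}\eta_I^2$ lies in the ideal of $\Z[W]$ generated by the $\eta_{I'}$ with $I'\in\Delta'$ and $I'<I$.
\item The map $I\mapsto a(I)$ is injective, $|a(I)|\leq m-2$, and $a(\{1,2\})=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every index $I'\neq I$ in the formula for $P_I$ is a proper subset of $I$ or a subset of $[j-1]$, so $I'<I$. If we replace each such $W_{I'}$ by $x^{I'}$, the two factors become $x^J\eta_I$ and $x^U\eta_I$. This proves (1). The numbers $i$ and $j$ are the two smallest elements of $[m]\setminus a(I)$, and $J$ consists of the elements of $a(I)$ larger than $j$. This proves (2).
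\end{proof}

For $a\subset[m]$ put $Q_a=W_{a\setminus\{m\}}W_{a\cap\{m\}}$. This polynomial has degree at most $2$, and it is congruent to $x^a$ modulo the $\eta_I$. We fix the integers
$$
b=m(m+1)+1,\qquad M=bm(d+2)+1,
$$
and we choose integers $N_I\geq M$ for $I\in\Delta'$ such that $N_{I'}\geq3N_I$ whenever $I'<I$.

\begin{definition}\label{def:X}
For a polynomial $H\in\OO[W,z]$ of degree at most $d$, put
$$
\Phi_H=\sum_{I\in\Delta'}\tau^{-2N_I}P_I+\sum_{l=1}^rQ_{[m]\setminus\{l\}}\,z_l^2+\tau\,Q_{[m]}\Big(\sum_{I\in\Delta}W_I\Big)^2-Q_{[m]}^2+\tau^MH.
$$
Let $X_H\subset\PP^{n+1}_K$ be defined by the homogenization of $\Phi_H$ in degree $d$.
\end{definition}

Apart from $\tau^MH$, all terms have degree at most $4$, so the definition makes sense. Let
$$
A=\{a(I):I\in\Delta'\}\cup\{[m]\setminus\{l\}:1\leq l\leq r\}.
$$
By Lemma \ref{lem:minors}(2), these are $n+1-m$ distinct proper subsets of $[m]$, and $\emptyset\in A$. We introduce new coordinates $x_1,\dots,x_m$ and $y_a$, $a\in A$, on $\mathbb{A}^{n+1}_K$ by
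$$
W_I=x^I+\tau^{N_I}y_{a(I)}\quad(I\in\Delta'),\qquad z_l=y_{[m]\setminus\{l\}}.
$$
In these coordinates we put
\begin{equation}\label{eq:sums}
g=\sum_{I\in\Delta}x^I,\qquad S=\sum_{a\in A}x^ay_a^2+\tau\,x^{[m]}g^2.
\end{equation}

\begin{lemma}\label{lem:normalform}
There is a polynomial $\Theta\in\OO[x,y]$ of degree at most $md$ such that
$$
\Phi_H=S-\big(x^{[m]}\big)^2+\tau^M\Theta.
$$
\end{lemma}

\begin{proof}
We have $\eta_I=\tau^{N_I}y_{a(I)}$, and $N_{I'}-2N_I\geq M$ for $I'<I$. So Lemma \ref{lem:minors}(1) gives $\tau^{-2N_I}P_I\equiv x^{a(I)}y_{a(I)}^2$ modulo $\tau^M\OO[x,y]$. For the other terms we use $W_I\equiv x^I$ modulo $\tau^M$. The degree bound holds because each old coordinate has degree at most $m$ in the new ones.
\end{proof}

\subsection{Proof of the main result}

\begin{theorem}\label{thm:valued}
Assume that the hypersurface $X=X_H$ of Definition \ref{def:X} is smooth. Then there is a field extension $L/K$ of transcendence degree at most $3n+5$ such that $X_L$ has a non-constant unramified class with $\Z/2$-coefficients.
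\end{theorem}

\begin{proof}
Let $F=K(X)$. We apply Proposition \ref{prop:criterion} to $\alpha=(x_1,\dots,x_m)$.

\textit{Step 1.} We construct the valuation $w_0$. For $a\in A\setminus\{\emptyset\}$ write $y_a=\tau y'_a$. Let $\Omega_0$ be the henselization of the rational function field $K(x,y')$ in $n$ variables for the Gauss extension of $v$. By Lemma \ref{lem:normalform}, $\Phi_H$ is a polynomial in $y_\emptyset$ over the valuation ring of $\Omega_0$, with reduction $y_\emptyset^2-(x^{[m]})^2$. By Hensel's lemma it has a root with residue $x^{[m]}$.

This defines an $\Omega_0$-point of $X$ whose coordinates generate a field of transcendence degree $n$ over $K$. It therefore defines an embedding $F\subset\Omega_0$, and we let $w_0$ be the induced valuation. Its value group is that of $K$. Its residue field is the rational function field in $x$ and $y'$ over the residue field of $K$, so $(\bar x_1,\dots,\bar x_m)\neq0$. We also see that $x_i$, $y_a$ and $g$ are nonzero in $F$.

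\textit{Step 2.} We choose the functions. The $f_j$ are
$$
\tau^bx_i,\quad\tau^bx_i^{-1}\quad(i\in[m]),\qquad\tau^by_a\quad(a\in A).
$$
Then condition (1) holds, and condition (4) holds by Step 1. The $c_l$ are
$$
1-\frac{g}{x^I}\quad(I\in\Delta),\qquad1-\frac{S}{x^ay_a^2}\quad(a\in A),\qquad1-\frac{S}{\tau x^{[m]}g^2}.
$$
Since $\tau$ is a square in $K$ and $[m]\notin A$, Lemma \ref{lem:pfister} applies to both sums in \eqref{eq:sums}. This gives condition (2). The total number of these functions is
$$
p+q=(2m+|A|)+(|\Delta|+|A|+1)=2n+3+|\Delta|\leq3n+5.
$$

\textit{Step 3.} We check condition (3). Let $w$ be a valuation of $F$ extending $v$ with $\min_jw(f_j)=0$. Then $-b\leq w(x_i)\leq b$ and $w(y_a)\geq-b$, so that
$$
w(\tau^M\Theta)\geq M-bmd>2bm\geq2w(x^{[m]}).
$$
Since $\Phi_H=0$ in $F$, Lemma \ref{lem:normalform} gives $w(S)=2w(x^{[m]})$.

Assume for contradiction that no $c_l$ is a $1$-unit. This means that
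\begin{equation}\label{eq:nocancel}
w(x^I)\geq w(g),\qquad w(x^ay_a^2)\geq2w(x^{[m]}),\qquad w(\tau x^{[m]}g^2)\geq2w(x^{[m]})
\end{equation}
for all $I\in\Delta$ and $a\in A$. Put $e_i=-w(x_i)$. The first and third inequalities combine to
\begin{equation}\label{eq:polytope}
\sum_{i\in I}e_i-\sum_{i\notin I}e_i\leq1\qquad\text{for all }I\in\Delta.
\end{equation}
Let $\beta=\sum_{i<m}|e_i|$. We use \eqref{eq:polytope} for three kinds of sets. For $I=\{i<m:e_i>0\}$ it gives $\beta-e_m\leq1$. For $I=\{i,m\}$ with $i<m$ it gives
$$
2e_i\leq1+\sum_{j<m}e_j-e_m\leq1+\beta-e_m\leq2.
$$
For $I=\{m\}$ it then gives $e_m\leq1+\sum_{j<m}e_j\leq m$. It follows that $-1\leq e_m\leq m$ and $\beta\leq m+1$. Hence $|w(x_i)|\leq m+1<b$ for all $i$.

The second inequality in \eqref{eq:nocancel} now yields
$$
2w(y_a)\geq w(x^{[m]})+w(x^{[m]\setminus a})\geq-2m(m+1),
$$
so $w(y_a)>-b$. Thus $w(f_j)>0$ for every $j$, which contradicts the choice of $w$. This proves condition (3), and the theorem follows from Proposition \ref{prop:criterion}.
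\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $k$ has characteristic $0$, let $K_0=\Q$ with the $3$-adic valuation and let $\tau=3$. If $k$ has characteristic $p>2$, let $K_0=\F_p(\tau)$ with the $\tau$-adic valuation. Let $H$ be the polynomial of degree $d$ whose coefficients $h_\mu$ are independent variables. Let $K$ be an algebraic closure of $K_0(h_\mu)$, with a valuation extending the Gauss extension.

The coefficients of $\Phi_H$ are algebraically independent over $K_0$. In particular $X_H$ is smooth. Since $k$ is uncountable and algebraically closed, there is an embedding $K\subset k$ which sends these coefficients to those of the given very general hypersurface $X$. Then $X=X_H\times_Kk$, and the claim follows from Theorem \ref{thm:valued} and Lemma \ref{lem:basechange}.
\end{proof}

\begin{remark}
The polynomials $H$ with coefficients in $\Z$, or in $\F_p[\tau]$, are Zariski dense in the space of all polynomials of degree at most $d$. So $X_H$ is smooth for some such $H$. By Theorem \ref{thm:valued}, for all $d\geq4$ and $n\geq3$ there are smooth hypersurfaces over $\Q$, and over $\F_p(\tau)$ for odd $p$, whose unramified cohomology is not universally trivial over the algebraic closure.
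\end{remark}

\begin{remark}
The proof needs the variables $t_j$ and $s_l$ to lie in a henselian ground field, and the degree $m+p+q$ of the class exceeds $n$. It therefore does not decide whether a very general Fano hypersurface has nonzero unramified cohomology of positive degree over $k$ itself. It also says nothing about cubics, or about whether universal triviality of unramified cohomology implies a decomposition of the diagonal in general.
\end{remark}

\begin{thebibliography}{BBPZ26}

\bibitem[AM72]{AM72} M. Artin and D. Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. (3) \textbf{25} (1972), 75--95.

\bibitem[ACTP17]{ACTP17} A. Auel, J.-L. Colliot-Th\'el\`ene and R. Parimala, \emph{Universal unramified cohomology of cubic fourfolds containing a plane}, in: Brauer groups and obstruction problems, Progr. Math. \textbf{320}, Birkh\"auser, 2017, 29--55.

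\bibitem[BBPZ26]{BBPZ26} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka and Z. Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[CT95]{CT95} J.-L. Colliot-Th\'el\`ene, \emph{Birational invariants, purity and the Gersten conjecture}, Proc. Sympos. Pure Math. \textbf{58}, Part 1, Amer. Math. Soc., 1995, 1--64.

\bibitem[CT15]{CT15} J.-L. Colliot-Th\'el\`ene, \emph{Descente galoisienne sur le second groupe de Chow: mise au point et applications}, Doc. Math., Extra Volume Merkurjev (2015), 195--220.

\bibitem[CTO89]{CTO89} J.-L. Colliot-Th\'el\`ene and M. Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. \textbf{97} (1989), 141--158.

\bibitem[CTPa90]{CTPa90} J.-L. Colliot-Th\'el\`ene and R. Parimala, \emph{Real components of algebraic varieties and \'etale cohomology}, Invent. Math. \textbf{101} (1990), 81--99.

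\bibitem[CTP16]{CTP16} J.-L. Colliot-Th\'el\`ene and A. Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016), 371--397.

\bibitem[EL72]{EL72} R. Elman and T. Y. Lam, \emph{Pfister forms and $K$-theory of fields}, J. Algebra \textbf{23} (1972), 181--213.

\bibitem[EP05]{EP05} A. J. Engler and A. Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem[HPT18]{HPT18} B. Hassett, A. Pirutka and Y. Tschinkel, \emph{Stable rationality of quadric surface bundles over surfaces}, Acta Math. \textbf{220} (2018), 341--365.

\bibitem[Hot26]{Hot26} J. Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[LX26]{LX26} J. Liang and S. Xu, \emph{Decompositions of the diagonal of complete intersections in products of projective spaces}, arXiv:2611.18966.

\bibitem[Mah82]{Mah82} L. Mah\'e, \emph{Signatures et composantes connexes}, Math. Ann. \textbf{260} (1982), 191--210.

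\bibitem[Mer08]{Mer08} A. Merkurjev, \emph{Unramified elements in cycle modules}, J. London Math. Soc. (2) \textbf{78} (2008), 51--64.

\bibitem[Ott26]{Ott26} J. C. Ottem, \emph{Very general quartic sixfolds are not stably rational}, arXiv:2609.10231.

\bibitem[PS23]{PS23} N. Pavic and S. Schreieder, \emph{The diagonal of quartic fivefolds}, Algebr. Geom. \textbf{10} (2023), 754--778.

\bibitem[Sch19]{Sch19} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

\bibitem[SGA4]{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3, Lecture Notes in Math. \textbf{305}, Springer, 1973.

\bibitem[Tot16]{Tot16} B. Totaro, \emph{Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. \textbf{29} (2016), 883--891.

\bibitem[Voi15]{Voi15} C. Voisin, \emph{Unirational threefolds with no universal codimension 2 cycle}, Invent. Math. \textbf{201} (2015), 207--237.

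\end{thebibliography}

\end{document}
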